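\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\mathsf{Tr}}
\newcommand{\diag}{\mathsf{diag}}
\newcommand{\rk}{\mathsf{rk}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A Local Lemma for Matroid Rounding:\\ Optimal Bounds for Degree-Bounded Matroids and Crossing Spanning Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2008, Kir\'aly, Lau and Singh showed that a fractional base of a matroid can be rounded, at no increase in cost, with additive error $2k-1$ in each of a given family of cardinality constraints. Here $k$ is the largest number of constraints containing one element. For partition matroids, the Lov\'asz Local Lemma loses only a factor $O(\log k/\log\log k)$. For general matroids, and already for spanning trees, the known bounds were polynomial in $k$ or grew with the size of the instance.

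\smallskip
We determine the optimal rounding error up to a constant factor, for every $k$ and every right-hand side, and attain it algorithmically. In particular, the minimum crossing spanning tree problem can be solved at optimal cost with multiplicative violation $O(\log k/\log\log k)$ and, simultaneously, additive violation $O(\sqrt k)$. The bounds persist when the side constraints are themselves matroids. This improves the factor $k$ known for approximate multi-matroid intersection to the optimal $O(\log k/\log\log k)$.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

The \emph{degree-bounded matroid} problem is the following. We are given a matroid $\cM$ on $[n]$, costs $c\in\R^n$, sets $S_1,\dots,S_m\subseteq[n]$ and integers $b_i\ge1$. We seek a cheapest base $B$ with $|B\cap S_i|\le b_i$ for all $i$. For graphic matroids this is the \emph{minimum crossing spanning tree} problem \cite{BGRS04}. Feasibility is NP-hard, as it includes Hamiltonian path. One therefore solves the natural linear program and rounds its solution $x$ to a base, and the question is how much the side constraints must be violated. The main parameter is the \emph{degree} $k$, the largest number of sets that contain one element.

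\medskip\noindent\textbf{Iterated Rounding.}
Extending the work of Singh and Lau on vertex degrees \cite{SL15}, Bansal, Khandekar and Nagarajan \cite{BKN09} obtained additive violation $k-1$ for spanning trees. Kir\'aly, Lau and Singh \cite{KLS12} obtained $k-1$ for all matroids, and $2k-1$ for two-sided constraints. Linhares, Olver, Swamy and Zenklusen \cite{LOSZ20} allowed an arbitrary matroid on each $S_i$ as a side constraint, and found a base $B$ such that each $B\cap S_i$ is a union of $k$ independent sets.

\medskip\noindent\textbf{Randomized Rounding.}
Negatively correlated rounding gives multiplicative violation $O(\log m/\log\log m)$ \cite{CVZ10,AGM17}. Random walks in the base polytope combine such guarantees with those of iterated rounding, and give additive violation $\sqrt k$ times a factor that grows with $n$ or $m$ \cite{BN16,Ban24}. All of these improvements over $O(k)$ depend on the size of the instance.

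\medskip\noindent\textbf{The Local Lemma.}
If $\cM$ just chooses one element from each part of a partition, the Lov\'asz Local Lemma replaces $m$ by $k$ and gives the factor $O(\log k/\log\log k)$ \cite{LLRS01,HS19}. The argument relies on the independence of the parts. In a general matroid, removing an element from a base can force the insertion of an element in unrelated constraints. To our knowledge, no bound that is subpolynomial in $k$ and free of $n$ and $m$ was known even for spanning trees.

\subsection{Our Results and Approach}

For $\nu,\ell>0$ and $\mu,k\ge1$, define
\[
\beta(\nu,\ell):=\frac{\ell}{\ln(1+\sqrt{\ell/\nu})},\qquad
\psi(\mu,k):=\beta\big(\nu,\ln(ek/\nu)\big)\ \text{ with }\nu=\min\{\mu,k\}.
\]
Up to constants, $\beta(\nu,\ell)$ is the deviation that the Chernoff bound allows at mean $\nu$ and failure probability $e^{-\ell}$. It is increasing in both arguments and homogeneous of degree one. Also $\beta(\nu,\ell)\ge\sqrt{\nu\ell}$ always, and $\beta(\nu,\ell)\le2\sqrt{\nu\ell}$ when $\ell\le\nu$. For $k\ge3$,
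\[
\psi(\mu,k)\asymp
\begin{cases}
\ln k\,/\ln(e\ln k/\mu), & 1\le\mu\le\ln k,\\
\sqrt{\mu\ln(ek/\mu)}, & \ln k\le\mu\le k,\\
\sqrt k, & \mu\ge k.
\end{cases}
\]
We write $a^2$ for the entrywise square of a vector $a$, and $x(S)=\sum_{j\in S}x(j)$. All implied constants are absolute.

\begin{theorem}[Linear side constraints]\label{thm:linear}
Let $x$ lie in the base polytope of a matroid $\cM$ on $[n]$, and let $c\in\R^n$ and $k\ge1$. Let $a_1,\dots,a_m\in[-1,1]^n$ satisfy $\sum_i a_i(j)^2\le k$ for every $j$, and let $\mu_i\ge\max\{1,\ip{a_i^2}{x}\}$. Then there is a base $B$ with $c(B)\le\ip cx$ and
\[
|\ip{a_i}{\one_B-x}|=O(\psi(\mu_i,k))\qquad\text{for all }i.
\]
It can be found in expected time $\poly(n,m,k)$.\footnote{Matroids are given by rank oracles. As is customary for such walks, we count real arithmetic operations and treat spectral decompositions and semidefinite programs as solved exactly.}
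\end{theorem}

Take $a_i=\one_{S_i}$ and $\mu_i=b_i$. We get a base of at most the optimal cost with
\[
|B\cap S_i|\le\min\Big\{O\Big(\frac{\log k}{\log\log k}\Big)b_i,\ \ b_i+O(\sqrt k)\Big\}\qquad\text{for all }i.
\]

Our second result says that matroids are no more expensive as side constraints than cardinality bounds. Let $P(\cN)=\{z\ge0: z(F)\le\rk_\cN(F)\text{ for all }F\}$.

\begin{theorem}[Matroid side constraints]\label{thm:matroid}
Let $x$ lie in the base polytope of $\cM$, and let $c\in\R^n$. Let $\cN_1,\dots,\cN_m$ be matroids on sets $S_i\subseteq[n]$, with every element in at most $k$ of the sets. Suppose that $x|_{S_i}\in q_iP(\cN_i)$, where $q_i\ge1$. Then there is a base $B$ of $\cM$ with $c(B)\le\ip cx$ such that each $B\cap S_i$ is a union of
\[
q_i+O(\psi(q_i,k))
\]
independent sets of $\cN_i$. If all $q_i\le\sqrt k$, it can be found in expected polynomial time.
\end{theorem}

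For $q_i=1$, this replaces the $k$ of \cite{LOSZ20} by $O(\log k/\log\log k)$. At the other extreme, suppose that a ground set is covered by $\chi\ge2$ independent sets in each of $k$ matroids. Let $\cM$ choose one of two copies of each element. The theorem then splits the ground set into two parts, each covered by $\chi/2+O(\sqrt k)$ independent sets in every matroid.

Both theorems are optimal. For Theorem \ref{thm:matroid}, apply the next result with each $\cN_i$ uniform of rank one.

\begin{theorem}[Matching lower bound]\label{thm:lower}
For every sufficiently large integer $k$ and every integer $\mu\ge1$, there are a multigraph, a point $x$ in its spanning tree polytope, and $k$ edge sets with $x(S_i)=\mu$, such that every spanning tree $B$ has $|B\cap S_i|\ge\mu+\Omega(\psi(\mu,k))$ for some $i$.
\end{theorem}

\noindent\textbf{The Approach in Brief.}
We build on the idea with which Bansal and Jiang \cite{BJ25} improved the bound for the Beck--Fiala problem. A rounding walk can protect a row that is about to be violated by moving orthogonally to it, provided such rows are few compared with the variables still alive. Bansal and Jiang keep them few by tracking the total weight of the rows through each \emph{column}. They control these column weights by blocking the top singular directions along which many rows would move together.

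This mechanism needs only a constant fraction of the dimensions and no product structure. We show that it can take the place of the Local Lemma, inside a polytope and for constraints that are revealed during the walk.

The analysis in \cite{BJ25} ends in a union bound over columns, which would leave a dependence on $n$. We control the top eigenvalue of a matrix of row weights instead. Spectral potentials built from row barriers come from the recent algorithms for the Koml\'os problem of Guo, Fang and Lu \cite{GFL26b} and Li \cite{Li26}, and the credit for that device is theirs. Our weights are small powers of Raghavan's pessimistic estimators \cite{Rag88}. For Theorem \ref{thm:matroid} we combine the walk with the matroid refinement of \cite{LOSZ20}.

\subsection{Roadmap}
Section \ref{sec:overview} explains the ideas in a special case. Section \ref{sec:walk} constructs and analyzes the walk, and proves Theorem \ref{thm:linear}. Sections \ref{sec:matroid} and \ref{sec:lower} prove Theorems \ref{thm:matroid} and \ref{thm:lower}.

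\subsection{Further Related Works}

\noindent\textbf{The Koml\'os Problem.}
After the advances in \cite{BJ25,BJ26}, the Koml\'os and Beck--Fiala conjectures were proved by Guo, Fang and Lu \cite{GFL26a}; see also \cite{KL26}, and \cite{GFL26b,Li26,Alt26} for algorithms. These results concern signings. The $O(\sqrt k)$ regime of Theorem \ref{thm:linear} is their extension to matroid bases, and it may also be obtainable by adding matroid constraints to those algorithms. Our main contributions are the regime $\mu\ll k$, where the error can be exponentially smaller than $\sqrt k$, and Theorem \ref{thm:matroid}.

\medskip\noindent\textbf{Dependent Spaces and Sampling.}
Versions of the Local Lemma are known for symmetric spaces such as permutations and the spanning trees of a complete graph; see \cite{HV20}. Random sampling in matroids, with logarithmic loss in the rank, was studied by Karger \cite{Kar98}.

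\section{Overview of Ideas}\label{sec:overview}

This section is informal and is not used in the proofs. Assume that $a_i=\one_{S_i}$ and $x(S_i)=1$.

\medskip\noindent\textbf{Walking in the Base Polytope.}
We move a point $x_t$ in small random steps, starting from $x_0=x$. If $n_t$ coordinates of $x_t$ are fractional, or \emph{alive}, the face containing $x_t$ has dimension at least $n_t/2$. So we can \emph{block} a further small constant fraction of $n_t$ vectors, that is, move orthogonally to them. In particular, we can block every row with more than $100k$ alive elements.

\subsection{An $O(\log m/\log\log m)$ Bound}
For a small constant $\gamma$, give row $i$ the weight
\[
\Phi_i=\prod_{j\in S_i}\left(\frac{1+x_t(j)(e^\theta-1)}{1+x_0(j)(e^\theta-1)}\right)^{\gamma}.
\]
The exponent makes $\Phi_i$ concave in each coordinate. If the coordinates of a step are only mildly correlated, this concavity makes $\Phi_i$ a supermartingale. So with constant probability all final weights are at most $2m$. At the end $\theta|B\cap S_i|\le\gamma^{-1}\ln\Phi_i+e^\theta$, and the choice $e^\theta=\sqrt{\log m}$ gives the bound.

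\medskip\noindent\textbf{The Obstacle.}
To replace $m$ by $k$, we would call a row \emph{dangerous} when its weight reaches $\poly(k)$, and block it. Only a $1/\poly(k)$ fraction of the rows ever become dangerous. But late in the walk $n_t$ is far smaller than that, and the surviving columns might be exactly those that lie in many dangerous rows. Then we cannot block them all.

\subsection{Our Main Ideas}

\noindent\textbf{Column Weights.}
As in \cite{BJ25}, the obstacle disappears if the column weight $\sum_{i:j\in S_i}\Phi_i$ is at most $\poly(k)$ on average over the alive columns. This follows from a bound of $\poly(k)$ on the top eigenvalue $\lambda$ of the matrix $\sum_i\Phi_i\one_{S_i}\one_{S_i}^\top$, restricted to alive columns. Such a bound survives the deletion of any columns, so it does not matter which variables the matroid causes to die.

\medskip\noindent\textbf{Decoupling by Blocking.}
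Concavity of the weights pushes $\lambda$ down. Two effects push it up: many rows may move together, and the top eigenvector may rotate towards another eigenvector with a nearby eigenvalue. We remove the first effect by blocking the top singular vectors of a weighted gradient matrix. For the second, we drop every row with fewer than $100$ alive elements, at constant cost. The trace of the matrix is then at most $1/100$ of the sum of its entries. So few eigenvalues are comparable to $\lambda$, and we can block the rotation towards each of them.

\medskip\noindent\textbf{Making Matroid Constraints Local.}
A side matroid imposes exponentially many constraints on each element. We enforce them exactly, and split the matroid into two minors whenever one becomes tight. Each minor then costs only one dimension. Once a minor has $O(k)$ alive elements, these have only $O(k)^r$ flats of rank $r$, while such a flat fails with probability $k^{-Cr}$. This is a Local Lemma condition. The minors depend on the history of the walk, so we need a rounding theorem that accepts new rows as it runs.

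\section{Proof of the Rounding Theorem}\label{sec:walk}

\subsection{The Framework}

Fix $L:=100$ and $\gamma:=1/2000$. The walk starts at $x_0\in[0,1]^n$ and moves in discrete steps. Let $\V_t:=\{j:0<x_t(j)<1\}$ and $n_t:=|\V_t|$. The walk stops at the first time $T$ with $n_T<L$. At each time $t$ a \emph{controller}, which sees the history, acts as follows.
\begin{enumerate}
\item[(C1)] It names a polytope $Q_t\subseteq[0,1]^n$ containing $x_t$, such that the minimal face of $Q_t$ containing $x_t$ has dimension at least $0.4n_t$. It changes the polytope at most $D$ times in total.
\item[(C2)] It may \emph{register} finitely many new rows. A row $i$ registered at time $t_i$ is a vector $a_i\in[-1,1]^n$ with a \emph{mass} $\mu_i\ge\max\{1,\ip{a_i^2}{x_{t_i}}\}$ and a \emph{budget} $k_i\in[1,K]$. The rows registered so far must always satisfy
\begin{equation}\label{eq:budget}
\sum_i a_i(j)^2/k_i\le1\qquad\text{for every column }j.
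\end{equation}
\end{enumerate}
The numbers $D$ and $K$ are fixed in advance.

\begin{theorem}[Adaptive local rounding]\label{thm:walk}
For every controller and every $c\in\R^n$, there is a random walk with $x_{t+1}\in Q_t$, $\E[T]=\poly(n,K,D)$ and $\ip c{x_T}=\ip c{x_0}$ that has the following properties.
\begin{enumerate}
\item[(a)] With probability one, $\ip{a_i}{x_T-x_{t_i}}\le O(\psi(\mu_i,k_i))$ for every registered row.
\item[(b)] Let $t\le T$ be a stopping time. Let $F\subseteq[n]$, $\mu\ge x_t(F)$ and $0<\ell\le K^2\mu$ be determined at time $t$. Then $x_T(F)-x_t(F)\le O(\beta(\mu,\ell))$ with conditional probability at least $1-e^{-\ell}$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Working Rows.}
For each registered row we keep a working copy $\bar a_i$, initially $a_i$, and call $s_i:=\|\bar a_i\|_2^2$ its \emph{size}. Entries of $\bar a_i$ in columns that are not alive are set to zero. Moreover, as long as some entry has $\bar a_i(j)^2>s_i/L$, we \emph{discard} it by setting it to zero, and recompute $s_i$. So sizes never increase, and before every step
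\begin{equation}\label{eq:flat}
\bar a_i(j)^2\le s_i/L\qquad\text{for all }i,j.
\end{equation}
A row is \emph{large} if $s_i>Lk_i$ and \emph{small} if $0<s_i\le Lk_i$. Rows of size zero are ignored.

\medskip\noindent\textbf{Phases.}
Let $\nu_i:=\min\{\mu_i,k_i\}$ and $\ell_i:=\ln(ek_i/\nu_i)\ge1$. Set
\[
\tau_{i,0}:=Lk_i,\qquad \tau_{i,r}:=2^{1-r}L\nu_i\quad(r\ge1).
\]
A small row is in \emph{phase} $r$ if $\tau_{i,r+1}<s_i\le\tau_{i,r}$. Phases may be skipped, and phase $0$ can occur only if $\nu_i=\mu_i$. The row uses the parameter
\[
\theta_i:=\ln\big(1+\sqrt{\ell_i/\nu_i}\big)\ \text{ in phase }0,\qquad
\theta_i:=\sqrt{\ell_i/\tau_{i,r}}\ \text{ in phase }r\ge1.
\]

\subsection{Row Weights and Their Evolution}

Every small row has a weight $\Phi_i$, which is set to $1$ whenever the row enters a phase. When the walk moves from $x_t$ to $x_t+\delta$, we multiply $\Phi_i$ by
\begin{equation}\label{eq:update}
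\prod_j\big(1+g_i(j)\delta(j)\big)^\gamma,\qquad\text{where}\quad
g_i(j):=\frac{e^{\theta_i\bar a_i(j)}-1}{1+x_t(j)(e^{\theta_i\bar a_i(j)}-1)}.
\end{equation}
In every phase $|\theta_i\bar a_i(j)|\le\sqrt{\ell_i}\le\ell_i$, and so $|g_i(j)|\le e^{\ell_i}\le3K$. Hence $\|g_i\|_2\le\Gamma:=3K\sqrt n$. All steps will satisfy
\[
\|\delta\|_2\le h:=1/(50n\Gamma^2).
\]

\begin{lemma}[Change of a weight]\label{lem:step}
Suppose that $\|g\|_2\|\delta\|_2\le\sigma\le1/2$, and write $\prod_j(1+g(j)\delta(j))^\gamma=1+\gamma\ip g\delta+\zeta$. Then $|\zeta|\le\sigma^2$, $|\gamma\ip g\delta+\zeta|\le\sigma$, and
\[
\zeta\le2\gamma^2\ip g\delta^2-\frac\gamma8\ip{g^2}{\delta^2}.
\]
\end{lemma}
\begin{proof}
For $|b|\le1/2$ we have $b-b^2\le\ln(1+b)\le b-b^2/4$. So the product equals $e^{u-v}$, where $u=\gamma\ip g\delta$ and $\frac\gamma4\ip{g^2}{\delta^2}\le v\le\gamma\ip{g^2}{\delta^2}\le\gamma\sigma^2$. Since $1+w\le e^w\le1+w+w^2$ for $|w|\le1$,
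\[
-v\le\zeta\le-v+2u^2+2v^2\le2u^2-v/2.
\]
All three claims follow.
\end{proof}

\begin{lemma}[Weights control deviations]\label{lem:chernoff}
Suppose that a weight $\Phi$ with parameter $\theta$ is started at value $1$, at the point $x$ and with working row $a$. Let $\Delta$ be the sum of $\ip{\bar a}{\delta}$ over the steps taken since then. Then
\[
\theta\Delta\le\gamma^{-1}\ln\Phi+\min\Big\{\tfrac12(e^\theta-1)^2\ip{a^2}{x},\ \tfrac18\theta^2\|a\|_2^2\Big\}.
\]
\end{lemma}
\begin{proof}
Let $x'(j)$ be the value of coordinate $j$ when its entry was set to zero, or its current value if this has not happened. Put $f_j(y):=\ln(1+y(e^{\theta a(j)}-1))$. The factors in \eqref{eq:update} telescope, so
\[
\gamma^{-1}\ln\Phi=\sum_j\big(f_j(x'(j))-f_j(x(j))\big),\qquad \Delta=\ip a{x'-x}.
\]
By concavity, $f_j(y)\ge\theta a(j)y$ on $[0,1]$. It remains to bound $f_j(x(j))-\theta a(j)x(j)$. By Hoeffding's lemma this is at most $\theta^2a(j)^2/8$. Since $|a(j)|\le1$, it is also at most
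\[
x(j)\big(e^{\theta a(j)}-1-\theta a(j)\big)\le x(j)a(j)^2(e^\theta-1-\theta)\le\tfrac12x(j)a(j)^2(e^\theta-1)^2.\qedhere
\]
\end{proof}

\subsection{The Matrix of Column Weights}

For a small row, define the following quantities, with vectors indexed by $\V_t$:
\[
p_i:=\bar a_i^2/k_i,\qquad \rho_i:=\|p_i\|_1=s_i/k_i,\qquad z_i:=\sqrt{\Phi_i/(3L)}\;p_i.
\]
Call the row \emph{dangerous} if $\Phi_i\rho_i^2\ge L^3$. Our potential is the largest eigenvalue $\lambda$ of the $\V_t\times\V_t$ matrix
\[
M:=Z+R+\tfrac1n\one\one^\top,\qquad Z:=\sum_{i\text{ small}}z_iz_i^\top.
\]
Here $R$ is a diagonal \emph{reserve} that pays for future phases. Before any row is registered, $R=I$. Whenever a row $i$ enters a phase, we subtract $\frac{\rho_i}{3L}\diag(p_i)$ from $R$.

The values of $\rho_i$ at the starts of the phases of row $i$ sum to at most $\sum_{r\ge0}\tau_{i,r}/k_i\le3L$. So the row takes at most $a_i(j)^2/k_i$ from $R_{jj}$ in total, and \eqref{eq:budget} gives $0\preceq R\preceq I$. In particular $Z\preceq M$, and every entry of $M$ is at least $1/n$.

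Let $\lambda=\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $M$, with orthonormal eigenvectors $u=u_1,u_2,\dots$. By the Perron--Frobenius theorem we may take $u$ positive.

\begin{lemma}[Few directions need blocking]\label{lem:count}
Suppose that $\lambda\le6$. Then there are at most $n_t/100$ large rows, at most $n_t/100$ dangerous rows, and at most $1+0.06n_t$ eigenvalues of $M$ that exceed $2$.
\end{lemma}
\begin{proof}
Summing \eqref{eq:budget} over $\V_t$ gives $\sum_is_i/k_i\le n_t$, which bounds the number of large rows. Next,
\[
\frac1{3L}\sum_{i\text{ small}}\Phi_i\rho_i^2=\one^\top Z\one\le6n_t,
\]
so at most $18n_t/L^2$ rows are dangerous. Finally, \eqref{eq:flat} gives $\|p_i\|_2^2\le\rho_i^2/L$, and hence $\Tr(Z)\le\one^\top Z\one/L\le0.06n_t$. Thus the positive semidefinite matrix $M-R$ has trace at most $1+0.06n_t$. As $R\preceq I$, it has at least as many eigenvalues above $1$ as $M$ has above $2$.
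\end{proof}

\subsection{Definition of the Walk}

We define the step at time $t$ assuming that $\lambda\le6$. Lemma \ref{lem:potential} will show that this always holds. We use the following result of Bansal and Garg \cite{BG17}, in the form given in \cite[Theorem 2.5]{Ban24} with both parameters set to $1/10$.

\begin{fact}\label{fact:sdp}
For every subspace $W\subseteq\R^d$ of dimension at most $0.8d$, a semidefinite program finds a matrix $U\succeq0$ with $Uw=0$ for all $w\in W$, $U_{jj}\le1$ for all $j$, $\Tr(U)\ge d/10$, and $U\preceq10\,\diag(U)$.
\end{fact}

\noindent\textbf{Blocking.}
We impose the following linear conditions on the step $\delta\in\R^{\V_t}$. Sums over $i$ range over small rows.
\begin{enumerate}
\item[(B1)] \emph{Feasibility and cost.} The step is parallel to the minimal face of $Q_t$ containing $x_t$, and is orthogonal to $x_t$ and to $c$. (As $Q_t\subseteq[0,1]^n$, all directions of this face are supported on $\V_t$.)
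\item[(B2)] \emph{Large rows.} $\ip{\bar a_i}\delta=\ip{\bar a_i^2}\delta=0$ for each large row.
\item[(B3)] \emph{Dangerous rows.} $\ip{g_i}\delta=0$ for each dangerous row.
\item[(B4)] \emph{Top eigenvectors.} $\sum_i\ip{z_i}u\ip{z_i}{u_l}\ip{g_i}\delta=0$ for each $l$ with $\lambda_l>2$.
\item[(B5)] \emph{Top singular vectors.} Let $H:=\sum_i\ip{z_i}u^2g_ig_i^\top$ and $\Lambda:=\diag(H)$, restricted to the coordinates with $H_{jj}>0$. We require $\Lambda^{1/2}\delta$ to be orthogonal to the eigenvectors of $\Lambda^{-1/2}H\Lambda^{-1/2}$ with eigenvalue above $20$.
\end{enumerate}
The last matrix has trace at most $n_t$, so (B5) imposes at most $n_t/20$ conditions. It gives $\delta^\top H\delta\le20\,\delta^\top\Lambda\delta$, that is,
\begin{equation}\label{eq:decouple}
\sum_i\ip{z_i}u^2\ip{g_i}\delta^2\le20\sum_i\ip{z_i}u^2\ip{g_i^2}{\delta^2}.
\end{equation}
By Lemma \ref{lem:count} and $n_t\ge100$, the total number of conditions is at most
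\[
(0.6+0.02+0.01+0.06+0.05)n_t+3\le0.8n_t.
\]

\noindent\textbf{The Step.}
Apply Fact \ref{fact:sdp} to the span of the blocked vectors, and let $y_1,\dots,y_{n_t}$ be the columns of $U^{1/2}$. Each satisfies (B1)--(B5) and has norm at most $1$. Let $\eta$ be the largest number in $(0,h]$ such that $x_t\pm\eta y_j\in Q_t$ for all $j$. It exists because $x_t$ is in the relative interior of its minimal face. Choose $\delta$ uniformly from the $2n_t$ vectors $\pm\eta y_j$. Then, for every vector $g$,
\begin{equation}\label{eq:subiso}
\E[\delta]=0,\qquad \E\ip g\delta^2\le10\,\E\ip{g^2}{\delta^2}.
\end{equation}
After the step we update the weights. We then do the \emph{bookkeeping}: remove dead columns, accept new rows, discard entries, and end and begin phases.

Since $\delta\perp x_t$, each step increases $\|x_t\|_2^2$ by $\|\delta\|_2^2$. So on every run,
\begin{equation}\label{eq:total}
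\sum_{\text{steps}}\|\delta\|_2^2\le n.
\end{equation}

\subsection{The Rounding Error}

\begin{lemma}[Error of a registered row]\label{lem:error}
Every registered row satisfies $\ip{a_i}{x_t-x_{t_i}}\le O(\psi(\mu_i,k_i))$ at all times $t\ge t_i$.
\end{lemma}
\begin{proof}
We drop the index $i$. The error is the sum of $\ip{\bar a}\delta$ over the steps, plus at most $|a(j)|$ for each discarded entry. An entry is discarded only when $s<L$. It has absolute value at most $\sqrt s$, and discarding it multiplies $s$ by at most $1-1/L$. So discarded entries contribute at most $\sqrt L\sum_{d\ge0}(1-1/L)^{d/2}=O(1)$.

While the row is large, nothing is discarded, and (B2) keeps both $\ip a{x_t}$ and $\ip{a^2}{x_t}$ fixed. So these steps contribute nothing, and $\ip{\bar a^2}{x_t}\le\mu$ at the start of phase $0$.

Consider phase $r$. By Lemma \ref{lem:step}, a step at most doubles the weight, and by (B3) it does not increase the weight of a dangerous row. As $\rho>\tau_{r+1}/k$ during the phase, after each of its steps we have
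\[
\Phi\le2L^3(k/\tau_{r+1})^2=2L\cdot4^r(k/\nu)^2,\qquad\text{so}\qquad\ln\Phi\le O(\ell+r).
\]
Now apply Lemma \ref{lem:chernoff}. In phase $0$ we have $\nu=\mu$ and $(e^\theta-1)^2\mu=\ell$. So this phase contributes at most $O(\ell/\theta)=O(\beta(\nu,\ell))$. In phase $r\ge1$ we have $\theta^2\|\bar a\|_2^2\le\ell$. So it contributes at most
\[
O\big((\ell+r)\sqrt{\tau_r/\ell}\big)=O\big((1+r)2^{-r/2}\sqrt{\nu\ell}\big).
\]
Summing over $r$ and using $1\le\sqrt{\nu\ell}\le\beta(\nu,\ell)=\psi(\mu,k)$ proves the lemma.
\end{proof}

\subsection{The Potential Stays Bounded}

\begin{lemma}[Bookkeeping is free]\label{lem:book}
No bookkeeping operation increases $\lambda$.
\end{lemma}
\begin{proof}
Removing a column passes to a principal submatrix. Discarding an entry or ending a phase decreases the entries of a nonnegative symmetric matrix, which cannot increase its top eigenvalue. Beginning a phase adds $\frac1{3L}(p_ip_i^\top-\rho_i\diag(p_i))$ to $M$. This matrix is negative semidefinite by the Cauchy--Schwarz inequality.
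\end{proof}

\begin{lemma}[Perturbation bound]\label{lem:perturb}
We have $\lambda-\lambda_2\ge1/n$. Moreover, every symmetric matrix $E$ with operator norm $\|E\|\le1/(4n)$ satisfies
\[
\lambda_{\max}(M+E)\le\lambda+u^\top Eu+2\sum_{l\ge2}\frac{(u_l^\top Eu)^2}{\lambda-\lambda_l}.
\]
\end{lemma}
\begin{proof}
Write $u_2(j)=u(j)d_j$, so that $\sum_ju(j)^2d_j=0$ and $\sum_ju(j)^2d_j^2=1$. Using $Mu=\lambda u$, $M_{jj'}\ge1/n$ and $0<u(j)\le1$, we get
\[
\lambda-\lambda_2=\frac12\sum_{j,j'}M_{jj'}u(j)u(j')(d_j-d_{j'})^2\ge\frac1{2n}\sum_{j,j'}u(j)^2u(j')^2(d_j-d_{j'})^2=\frac1n.
\]
Now let $v=\sum_lv_lu_l$ be a unit vector. Expanding and substituting $v_1^2=1-\sum_{l\ge2}v_l^2$ gives
\[
v^\top(M+E)v\le\lambda+u^\top Eu+\sum_{l\ge2}\Big(2|v_l|\,|u_l^\top Eu|-(\lambda-\lambda_l-2\|E\|)v_l^2\Big).
\]
Here $\lambda-\lambda_l-2\|E\|\ge(\lambda-\lambda_l)/2$. Maximizing each summand over $v_l$ finishes the proof.
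\end{proof}

\begin{lemma}[Potential bound]\label{lem:potential}
On every run of the walk, $\lambda\le6$ at all times.
\end{lemma}
\begin{proof}
Consider a step $\delta$ taken when $\lambda\le6$, and let $\sigma:=\Gamma\|\delta\|_2\le1/(50n)$. By Lemma \ref{lem:step}, the update of the weights changes $M$ by $E=E_1+E_2$, where
\[
E_1=\gamma\sum_i\ip{g_i}\delta z_iz_i^\top,\qquad E_2=\sum_i\zeta_iz_iz_i^\top.
\]
Since $\|Z\|\le\lambda\le6$, we have $\|E\|\le6\sigma\le1/(4n)$ and $\|E_2\|\le6\sigma^2$. In particular, if $\lambda\le4$, then the new top eigenvalue is at most $5$.

Suppose that $\lambda>4$. By (B4), $u_l^\top E_1u=0$ whenever $\lambda_l>2$, and this includes $l=1$. For the other indices, $\lambda-\lambda_l\ge\lambda/2$. Apply Lemma \ref{lem:perturb} with $(u_l^\top Eu)^2\le2(u_l^\top E_1u)^2+2(u_l^\top E_2u)^2$ to get
\[
\lambda_{\max}(M+E)-\lambda\le u^\top E_2u+\frac8\lambda\|E_1u\|_2^2+4n\|E_2\|^2.
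\]
The matrix with columns $z_i$ has squared operator norm $\|Z\|\le\lambda$. Hence
\[
\|E_1u\|_2^2=\Big\|\sum_i\gamma\ip{g_i}\delta\ip{z_i}uz_i\Big\|_2^2\le\lambda\gamma^2\sum_i\ip{z_i}u^2\ip{g_i}\delta^2.
\]
Together with the upper bound on $\zeta_i$ in Lemma \ref{lem:step}, this yields
\[
\lambda_{\max}(M+E)-\lambda\le\sum_i\ip{z_i}u^2\Big(10\gamma^2\ip{g_i}\delta^2-\frac\gamma8\ip{g_i^2}{\delta^2}\Big)+144n\sigma^4.
\]
The sum is nonpositive by \eqref{eq:decouple}, because $200\gamma^2\le\gamma/8$. The last term is at most $144n\Gamma^4h^2\|\delta\|_2^2\le\|\delta\|_2^2/n$.

Before any row is registered, $\lambda\le2$. Bookkeeping never increases $\lambda$, and a step taken with $\lambda\le4$ leaves it at most $5$. By \eqref{eq:total}, all the other steps together increase it by at most $1$. The lemma follows by induction on the number of steps.
\end{proof}

\subsection{Putting Everything Together}

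\begin{proof}[Proof of Theorem \ref{thm:walk}]
By Lemma \ref{lem:potential}, the step is defined whenever $n_t\ge L$. A step with $\eta=h$ has $\E\|\delta\|_2^2\ge h^2/10$. By \eqref{eq:total}, the expected number of such steps is at most $10n/h^2$. If $\eta<h$, then one of the $2n_t$ possible moves reaches a face of lower dimension. While the polytope is unchanged, the dimension of the minimal face never increases. So the expected number of steps with $\eta<h$ is at most $2n^2(D+1)$.

The cost is preserved by (B1), and part (a) is Lemma \ref{lem:error}.

For part (b), start an auxiliary weight $\Phi$ at time $t$ for the row $\one_F$, with $\theta=\ln(1+\sqrt{\ell/\mu})$. It follows \eqref{eq:update}, has no phases or discarding, and does not influence the walk. Its vector $g$ has entries at most $\sqrt{\ell/\mu}\le K$, so Lemma \ref{lem:step} applies. By \eqref{eq:subiso} and $20\gamma^2\le\gamma/8$, the weight is a nonnegative supermartingale. Hence $\Phi\le e^\ell$ at time $T$ with probability at least $1-e^{-\ell}$. In that case Lemma \ref{lem:chernoff} gives $\theta\,(x_T(F)-x_t(F))\le\ell/\gamma+\ell/2$.
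\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Let $Q_t$ always be the base polytope of $\cM$. By the standard uncrossing argument (see \cite{Sch03,KLS12}), the rank constraints that are tight at $x_t$ are spanned by those of a chain. So the directions of the minimal face are the vectors in $\R^{\V_t}$ that sum to zero on each difference of consecutive sets of the chain. The point $x_t$ has an integer sum on each difference. Thus a difference that meets $\V_t$ contains at least two alive elements. The face therefore has dimension at least $n_t/2$, and (C1) holds. The face and the step length can be computed in polynomial time by submodular minimization.

At time $0$, register the rows $a_i$ and $-a_i$ with mass $\mu_i$ and budget $2k$, and run the walk from $x$. Doubling $k$ at most doubles each argument of $\beta$ in the definition of $\psi$. So Theorem \ref{thm:walk} gives $|\ip{a_i}{x_T-x}|=O(\psi(\mu_i,k))$.

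The point $x_T$ is a convex combination of bases that agree with it on its integral coordinates. Let $B$ be the cheapest such base, which the greedy algorithm finds. Then $c(B)\le\ip c{x_T}=\ip cx$. The vectors $\one_B$ and $x_T$ differ in fewer than $100$ coordinates, which adds $O(1)$ to each error.
\end{proof}

\section{Matroids as Side Constraints}\label{sec:matroid}

We now prove Theorem \ref{thm:matroid}. We use two classical facts.

\begin{fact}[\cite{Edm65}]\label{fact:edmonds}
For an integer $d$, a set $X$ is a union of $d$ independent sets of a matroid if and only if $|F|\le d\cdot\rk(F)$ for all $F\subseteq X$. This can be tested in polynomial time.
\end{fact}

\begin{fact}[\cite{Hau95}]\label{fact:haussler}
Consider a family of subsets of an $s$-element set, with VC dimension at most $r$, where $r\ge1$. If its members have pairwise symmetric differences of size at least $d$, where $0<d\le s$, then it has at most $(C_0s/d)^r$ members, for an absolute constant $C_0$.
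\end{fact}

\subsection{Refining the Matroids}

For each $i$, the controller keeps a partition of $S_i$ into nonempty \emph{pieces} $Y$, each carrying a minor $\cN_Y$ of $\cN_i$. A piece is either \emph{held} or \emph{released}. Initially $S_i$ is a single held piece carrying $\cN_i$. The polytope $Q_t$ consists of the points $y$ in the base polytope of $\cM$ that satisfy $y|_Y\in q_iP(\cN_Y)$ for every $i$ and every held piece $Y$ of $S_i$. At each time, including time $T$, the controller applies the following two rules until neither applies.

\begin{enumerate}
\item \textbf{Split.} Suppose that a held piece $Y$ has a nonempty proper subset $F$ with $x_t(F)=q_i\rk_{\cN_Y}(F)$. Replace $Y$ by the held pieces $F$ and $Y\setminus F$, carrying the restriction $\cN_Y|F$ and the contraction $\cN_Y/F$.
\item \textbf{Release.} If a held piece has at most $100k$ alive elements, release it.
\end{enumerate}

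A split keeps $x_t$ feasible. Indeed, for $G\subseteq Y\setminus F$,
\[
x_t(G)=x_t(G\cup F)-x_t(F)\le q_i\big(\rk_{\cN_Y}(G\cup F)-\rk_{\cN_Y}(F)\big)=q_i\rk_{\cN_Y/F}(G).
\]
Once neither rule applies, each held piece has at most one nontrivial tight rank constraint. Each held piece has more than $100k$ alive elements, and each element lies in at most $k$ pieces. So there are at most $n_t/100$ held pieces, and the minimal face has dimension at least $0.49n_t$. There are at most $nk$ splits and $nk$ releases in total. Thus (C1) holds with $D=2nk$. All pieces are released by time $T$.

We obtain $B$ from $x_T$ as in the proof of Theorem \ref{thm:linear}, so $c(B)\le\ip cx$. For a piece $Y$ released at time $t$, let $\cF_r$ be the family of flats of rank $r$ of the restriction of $\cN_Y$ to $Y\cap\V_t$. Alive elements of $Y$ are not loops, since $x_t|_Y\in q_iP(\cN_Y)$. So the flat of rank zero is empty.

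\begin{lemma}[Flats of released pieces suffice]\label{lem:flats}
Suppose that every piece $Y$ of $S_i$, with release time $t$, satisfies
\begin{equation}\label{eq:flats}
x_T(F)-x_t(F)\le O\big(r\,\psi(q_i,k)\big)\qquad\text{for all }r\ge1\text{ and }F\in\cF_r.
\end{equation}
Then $B\cap S_i$ is a union of $q_i+O(\psi(q_i,k))$ independent sets of $\cN_i$.
\end{lemma}
\begin{proof}
Let $G$ be a flat of $\cN_Y$. Then $F=G\cap\V_t$ belongs to $\cF_r$ for some $r\le\rk(G)$, and the coordinates in $G\setminus F$ do not change after time $t$. Passing from $x_T$ to $B$ adds less than $100$ to $F$, and adds nothing if $r=0$. Therefore
\[
|B\cap G|=x_t(G)+|B\cap F|-x_t(F)\le\big(q_i+O(\psi(q_i,k))\big)\rk(G).
\]
Taking closures extends this bound to all $G\subseteq Y$. By Fact \ref{fact:edmonds}, $B\cap Y$ is a union of $q_i+O(\psi(q_i,k))$ independent sets of $\cN_Y$.

The union of an independent set of a restriction $\cN|F$ with one of $\cN/F$ is independent in $\cN$. By induction on the splits, a union of one independent set from each piece is independent in $\cN_i$. So the covers of the pieces combine into a cover of $B\cap S_i$ with the same number of sets.
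\end{proof}

It remains to choose the rows that the controller registers when it releases a piece. Fix a piece released at time $t$, and write $q=q_i$.

\subsection{The Algorithm for $q\le\sqrt k$}

Let $b:=200k$, and let $r_0\ge1$ be the least integer with $b^{r_0}\ge nk$. A flat of rank $r$ is the closure of $r$ elements, so $|\cF_r|\le(100k)^r$. For each $1\le r\le r_0$ and $F\in\cF_r$, register $\one_F$ with mass $qr$ and budget $kb^r$.

An element lies in at most $k$ released pieces, and $k\sum_{r\ge1}(100k)^r/(kb^r)=1$. So \eqref{eq:budget} holds. The rows can be listed in polynomial time, and $K:=kb^{r_0}$ is polynomial in $n$ and $k$. Since $\ln(ekb^r)\le2r\ln b$, Theorem \ref{thm:walk}(a) bounds the left side of \eqref{eq:flats} by
\[
O\big(\beta(qr,2r\ln b)\big)=O\big(r\,\beta(q,\ln b)\big)=O\big(r\,\psi(q,k)\big).
\]
The last step uses $\ln b=O(\ln(ek/q))$, which holds for $q\le\sqrt k$.

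For $r>r_0$, Theorem \ref{thm:walk}(b) with $\mu=qr$ and $\ell=2r\ln b$ gives the same bound for each flat, except with probability $b^{-2r}$. Summing over the at most $nk$ pieces, the total failure probability is at most
\[
nk\sum_{r>r_0}b^{r}\cdot b^{-2r}\le2/b\le1/100.
\]
We test the output using Fact \ref{fact:edmonds} and repeat if necessary. This proves the algorithmic part of Theorem \ref{thm:matroid}.

\subsection{The Bound for All $q$}

For larger $q$ we must replace $\ln k$ by $\ln(ek/\nu)$, and we do so by chaining. Let $\nu:=\min\{q,k\}$ and $\ell:=\ln(ek/\nu)$. If a set is shattered by $\cF_r$, then none of its elements is spanned by the others, and it lies in a flat of rank $r$. So $\cF_r$ has VC dimension at most $r$.

Let $J\ge0$ be the least integer with $2^{-J}\nu\le1$. For $0\le j\le J$, let $\cF_{r,j}$ be a maximal subfamily of $\cF_r$ whose pairwise symmetric differences have size at least $2^{-j}\nu$. Then $\cF_{r,J}=\cF_r$, and Fact \ref{fact:haussler} gives
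\[
|\cF_{r,j}|\le(100C_0\,2^jk/\nu)^r.
\]
For each $r\ge1$, $0\le j\le J$ and $F\in\cF_{r,j}$, register one row with budget $k_{r,j}:=2^{r+j+1}k\,|\cF_{r,j}|$, as follows.
\begin{itemize}
\item If $j=0$, the row is $\one_F$ with mass $100\nu r$. This is valid because $x_t(F)\le\min\{qr,100k\}$.
\item If $j\ge1$, the row is $\one_F-\one_{F'}$ with mass $2^{1-j}\nu>1$, where $F'$ is a nearest member of $\cF_{r,j-1}$. By maximality, this row has at most $2^{1-j}\nu$ nonzero entries.
\end{itemize}
Condition \eqref{eq:budget} holds because $\sum_{r\ge1,\,j\ge0}2^{-r-j-1}=1$. The budgets are bounded by a function of $k$, which we take as $K$. For each of these rows, the logarithm of the ratio of budget to mass is at most $O(r(\ell+j))$.

By Theorem \ref{thm:walk}(a), a row with $j=0$ has error at most $O(\beta(\nu r,r\ell))=O(r\,\psi(q,k))$. A row with $j\ge1$ and mass $\mu$ has error at most $O(\beta(\mu,r(\ell+j)))$, and trivially at most $\mu$. Since $\min\{\mu,\beta(\mu,w)\}\le2\sqrt{\mu w}$ for all $w>0$, its error is at most $O(\sqrt{2^{-j}\nu r(\ell+j)})$.

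For every $F\in\cF_r$, the vector $\one_F$ is a telescoping sum of one row from each level $j$. The levels $j\ge1$ contribute $O(\sqrt{r\nu\ell})=O(r\,\psi(q,k))$ in total. This proves \eqref{eq:flats}, and Lemma \ref{lem:flats} completes the proof of Theorem \ref{thm:matroid}. \qed

\section{The Lower Bound}\label{sec:lower}

The construction is the standard random one.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Choose integers $d\ge2$ and $1\le\mu'\le\mu$ as specified below. Take a path with $r=d\mu'$ edges, replace each edge by $d$ parallel edges, and let $x=1/d$ everywhere. Let $S_1,\dots,S_k$ be independent uniformly random spanning trees, so that $x(S_i)=\mu'$.

For a fixed tree $B$, the numbers $|B\cap S_i|$ are independent copies of $X\sim\mathrm{Bin}(r,1/d)$. There are $d^r$ trees. So if
\begin{equation}\label{eq:lb}
\Pr[X\ge w]>r\ln d/k,
\end{equation}
a union bound gives a choice of sets for which every tree has $|B\cap S_i|\ge w$ for some $i$. We then add $\mu-\mu'$ bridges, each with $x=1$, to the graph and to every set. It thus suffices to satisfy \eqref{eq:lb} with $w-\mu'=\Omega(\psi(\mu,k))$.

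Suppose first that $\mu\le(\ln k)/100$. Take $\mu'=\mu$, $d=\lceil\ln k\rceil$ and
\[
w=\Big\lfloor\frac{\ln k}{4\ln(\ln k/\mu)}\Big\rfloor.
\]
Then $2\mu\le w\le\ln k\le r$, and
\[
\Pr[X=w]\ge(r/w)^wd^{-w}(1-1/d)^r\ge(\mu/w)^w4^{-\mu}\ge k^{-1/2}.
\]
So \eqref{eq:lb} holds for large $k$, and $w-\mu\ge w/2=\Omega(\psi(\mu,k))$.

Otherwise, take $d=2$, $\mu'=\min\{\mu,\lfloor k/1000\rfloor\}$ and $w=\mu'+v$, where $v=\lfloor\frac1{40}\sqrt{\mu'\ln(k/\mu')}\rfloor$. For large $k$ we have $v=\Omega(\psi(\mu,k))$ and $v\le r/8$. For even $r$ and integers $0\le v\le r/8$, one has $\Pr[X\ge r/2+v]\ge\frac1{15}e^{-16v^2/r}$ \cite[Section 7.3]{MV08}. Here this is at least $\frac1{15}\sqrt{\mu'/k}>2\mu'\ln2/k$, which is \eqref{eq:lb}.
\end{proof}

\end{document}
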